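\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\depth}{\operatorname{depth}}

\title{The computation of a centerpoint in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a randomized algorithm which finds a centerpoint of $n$ rational points of $\R^d$, that is a point of depth at least $n/(d+1)$, in time polynomial in $n$, $d$ and the bit length of the input. The earlier polynomial algorithms known to us reach this depth only up to a constant factor.
\end{abstract}

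\maketitle

\section{Introduction}

This paper deals with the computation of a centerpoint of $n$ points $p_1,\dots,p_n$ of $\R^d$. The \emph{depth} of $x\in\R^d$ is the least number of the $p_i$, counted with multiplicity, lying in a closed halfspace which contains $x$. A \emph{centerpoint} is a point with
$$\depth(x)\geq \frac{n}{d+1}.$$
One exists by Rado's theorem \cite{Ra}, and the vertices of a simplex show that the constant cannot be raised. When $d$ is \emph{fixed} the problem is well understood. The centerpoints are the solutions of $n^{O(d)}$ linear inequalities, and one can be found in linear time in the plane \cite{JM} and in expected time $O(n^{d-1})$ for $d\geq3$ \cite{Chan}.

When $d$ is part of the input these inequalities are too many to be listed, and deciding whether a given point satisfies them is coNP-complete \cite{Te}. The first algorithm polynomial in both $n$ and $d$ is the randomized one of Clarkson, Eppstein, Miller, Sturtivant and Teng \cite{CEMST}. It iterates Radon's theorem and gives\footnote{In this introduction $c$ stands for a positive absolute constant.}
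$$\depth(x)\geq cn/d^{2}.$$
It was derandomized in quasipolynomial time in \cite{MS} and refined in \cite{HJ}. The best polynomial result we know of is Cherapanamjeri's \cite{Che}, also randomized:
$$\depth(x)\geq cn/d.$$
A true centerpoint can be obtained by solving a problem in $\mathrm{PPAD}\cap\mathrm{PLS}$ \cite{MMSS}. Whether it can be computed in polynomial time is a long-standing question (see the survey \cite{DGMM}). We answer it affirmatively for randomized algorithms.

We borrow our notation from Agrachev's method for systems of real quadrics \cite{AL}, which Lerario used in \cite{Le} to bound Betti numbers. It replaces a system $q=(q_0,\dots,q_d)$ with the inertia index of its linear combinations $\omega q$, and with the filtration
$$\Omega_0\subseteq\Omega_1\subseteq\cdots,\qquad \Omega_r=\{\omega\,|\,\ii^-(\omega q)\leq r\}.$$
The same index describes depth. For the system $q(w)=\sum w_i^2(1,p_i)$, the negative index of $\omega q$ is the number of points in an open halfspace. Thus the inequalities that we cannot list form one of the sets $\Omega_r$. They all hold at $x$ as soon as the intersection of the quadrics $q_j=x_jq_0$ contains a linear space of dimension greater than $r$.

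We approach such a space by a random walk, each step of which requires only linear algebra. For every $\omega\in\Omega_r$, the index keeps the walk on the correct side of $\omega$ up to a noise term. This alone is not enough, because the set of centerpoints can be exponentially thin. The main point is an inequality for a determinant, valid when the index is small, which prevents the walk from oscillating in the direction $\omega$. It follows that either the noise in this direction is exponentially small, or the walk makes a long excursion on the correct side. In both cases the time average of the walk satisfies the inequality up to an exponentially small error, which a classical rounding removes.

\section{General framework}

Let $d\geq1$ and let $q_0,\dots,q_d$ be real quadratic forms on $\R^N$, with symmetric matrices $Q_0,\dots,Q_d$. We always assume $Q_0=I$, and we regard $q$ as a map $\R^N\to\R^{d+1}$. For $\omega\in\R^{d+1}$ and $x\in\R^d$ we write
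$$\omega q=\sum_{j=0}^d\omega_jq_j,\qquad \omega Q=\sum_{j=0}^d\omega_jQ_j,\qquad \omega(x)=\omega_0+\sum_{j=1}^d\omega_jx_j.$$
The index $\ii^-(\omega q)$ is the number of negative eigenvalues of $\omega Q$, and $\Omega_r\subseteq\R^{d+1}$ is the set where it is at most $r$. We use $|\cdot|$ for Euclidean norms and $\|\cdot\|$ for the operator norm.

\begin{lemma}[Depth and index]\label{depth}
Let $m\geq1$, $N=nm$ and
$$q(w)=\sum_{i=1}^n|w^{(i)}|^2\,(1,p_i),\qquad w=(w^{(1)},\dots,w^{(n)})\in(\R^m)^n.$$
For $1\leq k\leq n$ we have $\depth(x)\geq k$ if and only if $\omega(x)\geq0$ for all $\omega\in\Omega_{m(k-1)}$. If the $p_i$ have integer coordinates of absolute value at most $B\geq1$, it suffices to test the integer vectors $\omega$ with $|\omega|\leq(d+1)!\,B^d$.
\end{lemma}

\begin{proof}
The index $\ii^-(\omega q)$ is $m$ times the number of $i$ with $\omega(p_i)<0$. If $\omega\in\Omega_{m(k-1)}$ and $\omega(x)<0$, the halfspace $\{y\,|\,\omega(y)\leq\omega(x)\}$ shows that $\depth(x)<k$.

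Conversely, suppose that a closed halfspace contains $x$ and fewer than $k$ of the points. Then $(1,x)$ is outside the cone generated by the vectors $(1,p_i)$ of the remaining points. This cone is defined by linear inequalities, each with a normal orthogonal to $d$ independent vectors chosen among its generators and the standard basis. By Cramer's rule we may take integer normals with entries at most $d!\,B^d$ in absolute value. One of these inequalities fails at $x$, and it belongs to $\Omega_{m(k-1)}$.
\end{proof}

The next theorem describes the exact object which our walk imitates. The analysis of the algorithm will not depend on it.

\begin{teo}[Proportional restrictions]\label{exact}
If $N>(d+1)(K-1)$, there are $V\in\R^{N\times K}$ and $x\in\R^d$ such that $V^\top(\omega Q)V=\omega(x)I$ for every $\omega$.
\end{teo}

\begin{proof}
Let $\Phi(V)$ be the list of the traceless parts of the matrices $V^\top Q_jV$, $0\leq j\leq d$. Since $Q_0=I$, it suffices to find $V\neq0$ with $\Phi(V)=0$. Suppose there is none, and let $V$ minimize $|\Phi|$ on the unit sphere, with minimum $\kappa>0$. If $d\Phi_V(X)=0$, then $\Phi(V\pm tX)=\Phi(V)+t^2\Phi(X)$. Averaging over the two signs gives $|\Phi(V)+t^2\Phi(X)|\geq \kappa(1+t^2|X|^2)$, and therefore
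\begin{equation}\label{pos}
\langle\Phi(V),\Phi(X)\rangle\geq \kappa^2|X|^2\qquad\text{for }X\in\ker d\Phi_V.
\end{equation}

Choose real symmetric matrices $\gamma(u)$, of some size $s$, which are linear in $u\in\R^K$ and satisfy $\gamma(u)^2=|u|^2I$ (a Clifford module). Consider the linear system
$$W^\top Q_jVu=\gamma(u)\psi_j\qquad(u\in\R^K,\ 0\leq j\leq d)$$
for $W\in\R^{N\times s}$ and $\psi_j\in\R^s$. It has $(d+1)Ks$ equations and $(N+d+1)s$ unknowns, hence a nonzero solution, in which necessarily $W\neq0$. For $1\leq i\leq s$ define $X_i\in\R^{N\times K}$ by $X_iu=W\gamma(u)e_i$. Then
$$(X_iu)^\top Q_jVu=|u|^2e_i^\top\psi_j,\qquad \sum_iq_j(X_iu)=|u|^2\operatorname{tr}(W^\top Q_jW).$$
The first identity gives $X_i\in\ker d\Phi_V$, and the second gives $\sum_i\Phi(X_i)=0$. Since some $X_i$ is nonzero, this contradicts \eqref{pos}.
\end{proof}

\begin{coro}[Rado's theorem]
Every finite family of points of $\R^d$ has a centerpoint.
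\end{coro}

\begin{proof}
Apply Theorem \ref{exact} to the forms of Lemma \ref{depth}, with $m=1$ and $K=\lceil n/(d+1)\rceil$. If $\omega(x)<0$, then $\omega q$ is negative definite on the image of $V$, so $\omega\notin\Omega_{K-1}$.
\end{proof}

\begin{remark}
Theorem \ref{exact} is sharp, as one sees by repeating $K-1$ times each vertex of a simplex. It proves the real symmetric case of a conjecture of Weaver \cite{We} on Hermitian matrices, which comes from the construction of quantum codes in \cite{KLV}. For Hermitian matrices Liu \cite{Li} proved the case $K=2$, and he reports Zhang's sufficient condition $N\geq(d+1)K-1$ \cite{Zh}. Both minimize the traceless parts and sum second variations. What we add is the Clifford module, which gives the exact bound for every $K$. We do not settle the Hermitian conjecture.
\end{remark}

\section{Preliminaries on the random walk}

From now on the $Q_j$ have integer entries, $r\geq0$ is an integer, and
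$$K=r+13,\qquad N>(d+1)K.$$
We fix an integer $L$ such that
\begin{equation}\label{L}
L\geq\max\{100,N\},\qquad \|\omega Q\|\leq2^L|\omega|\quad\text{for all }\omega.
\end{equation}
Thus $K\leq L/2$, $d+1\leq L/13$ and $|q(w)|\leq2^L|w|^2$. We make no attempt to optimize the exponents, and set
$$\Lambda=L^4,\qquad \eta=L^{-22},\qquad T=\Lambda/\eta^2=L^{48}.$$

The walk starts from $V_0=0\in\R^{N\times K}$, $\lambda_0=0\in\R^{d+1}$ and the identity matrix $\Sigma_0$ of size $d+1$. For $t=1,\dots,T$ it performs the following steps.
\begin{enumerate}
\item[(a)] Find by Gaussian elimination a nonzero integer solution $w$ of
$$V_{t-1}^\top Q_jw=0,\qquad 0\leq j\leq d.$$
There are only $(d+1)K<N$ equations.
\item[(b)] Multiply $w$ by an integer power of $2$ to get a vector $w_t$ for which $\mu_t=q(w_t)$ satisfies
\begin{equation}\label{step}
\eta^2/16\leq\mu_t^\top\Sigma_{t-1}^{-1}\mu_t\leq\eta^2.
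\end{equation}
This is possible because $q_0(w)>0$. Put
$$\lambda_t=\lambda_{t-1}+\mu_t,\qquad \Sigma_t=\Sigma_{t-1}+\mu_t\mu_t^\top.$$
\item[(c)] Draw an independent standard Gaussian vector $g_t\in\R^K$. Compute a matrix $V_t$, with entries in $2^{-2\Lambda}\Z$, such that
\begin{equation}\label{round}
\|V_t-(V_{t-1}+w_tg_t^\top)\|\leq2^{-\Lambda}.
\end{equation}
\end{enumerate}
The result of the walk is the average $\xi=(\xi_0,\dots,\xi_d)=\frac1T\sum_{t=1}^T\lambda_t$.

The equations in (a) are those of the greedy construction in \cite{KLV}. Gaussian steps in the kernel of the current constraints are familiar from discrepancy theory \cite{LM}. Measuring progress by $\det\Sigma_t$ is the elliptical potential argument of stochastic regression \cite{LW}.

To work with random bits, we write each Gaussian coordinate as $\sqrt{-2\ln u}\,\cos(2\pi v)$, with $u,v$ independent and uniform in $[0,1]$. Let $\G$ be the event that all the $KT$ numbers $u$ are at least $2^{-10L}$. It fails with probability at most $L^{49}2^{-10L}\leq4^{-L}$, and on $\G$ we have $|g_t|\leq L^2$. The algorithm gives up when the first $10L$ binary digits of some $u$ vanish. In the analysis we let the walk continue in this case too.

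\begin{lemma}\label{size}
We always have $I\preceq\Sigma_t\preceq e^{\Lambda}I$ and $\xi_0\geq e^{8L^2}$. On $\G$ we have $\|V_t\|\leq e^{\Lambda/3}$, and the walk takes $L^{O(1)}$ bit operations.
\end{lemma}

\begin{proof}
Each step multiplies $\det\Sigma$ by $1+\mu_t^\top\Sigma_{t-1}^{-1}\mu_t$, so
$$e^{t\eta^2/32}\leq\det\Sigma_t\leq e^{t\eta^2}.$$
Since $\Sigma_t\succeq I$, this gives $\|\Sigma_t\|\leq e^\Lambda$. For $t\geq T/2$ it also gives
$$e^{20L^2}\leq e^{\Lambda/(64(d+1))}\leq\|\Sigma_t\|\leq1+4^L\Big(\sum_{s\leq t}|w_s|^2\Big)^2.$$
The sum in parentheses is the zeroth coordinate of $\lambda_t$, which is therefore at least $e^{9L^2}$ for these $t$. It is positive for the other $t$, so $\xi_0\geq e^{8L^2}$.

Next, $|w_t|^4\leq(\Sigma_t)_{00}\leq e^\Lambda$. Hence on $\G$ we have $\|V_t\|\leq T(L^2e^{\Lambda/4}+1)\leq e^{\Lambda/3}$, and the entries of $V_t$ have $O(\Lambda)$ bits. The vector $w$ in (a) then has polynomial length. So does $w_t$, by the bounds on $\Sigma_{t-1}$, and so do the sums $\lambda_t$ and $\Sigma_t$. Finally, on $\G$ the accuracy \eqref{round} is reached in polynomial time from $O(\Lambda)$ digits of each $u$ and $v$.
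\end{proof}

Let $\T$ be the set of nonzero integer vectors $\omega\in\Omega_r$ with $|\omega|\leq2^L$. It has at most $e^{L^2}$ elements, and $\|\omega Q\|\leq4^L$ for each of them. To $\omega\in\T$ we attach the quantities
$$a_t=(\omega q)(w_t),\qquad \ell_t=\langle\omega,\lambda_t\rangle=\sum_{s\leq t}a_s,\qquad M_t=V_t^\top(\omega Q)V_t,$$
and the number $\nu>0$ given by
$$\nu^2=\omega^\top\Sigma_T\,\omega=|\omega|^2+\sum_{t=1}^Ta_t^2.$$
Notice that $a_t$ is determined before $g_t$ is drawn. By Lemma \ref{size}, \eqref{step} and the Cauchy--Schwarz inequality,
\begin{equation}\label{nu}
1\leq\nu\leq2^Le^{\Lambda/2},\qquad |a_t|\leq\eta\nu.
\end{equation}
The next lemma says that $M_t$ is scalar up to a noise measured by $\nu$.

\begin{lemma}\label{noise}
On $\G$, outside an event of probability at most $4^{-L}$, all $\omega\in\T$ and $t\leq T$ satisfy
$$\|M_t-\ell_tI\|\leq L^6\nu.$$
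\end{lemma}

\begin{proof}
By (a) the mixed terms vanish when we expand $M_t$. Thus
$$M_t=M_{t-1}+a_tg_tg_t^\top+R_t,$$
where the rounding error satisfies $\|R_t\|\leq4^L2^{-\Lambda}(2e^{\Lambda/3}+1)\leq1/T$ on $\G$. It remains to bound $\sum_{s\leq t}a_s(g_sg_s^\top-I)$.

Fix $\omega$ and a power of two $\sigma\in[1,2^\Lambda]$. Put $a_t'=a_t$ if $\sum_{s\leq t}a_s^2\leq\sigma^2$, and $a_t'=0$ otherwise. Let $\zeta_t$ be a fixed entry of $g_tg_t^\top-I$, and let $Y_t=\sum_{s\leq t}a_s'\zeta_s$. The moment generating function of $\zeta_t$ is either $(1-\theta^2)^{-1/2}$ or $e^{-\theta}(1-2\theta)^{-1/2}$. Both are at most $e^{2\theta^2}$ for $|\theta|\leq1/4$. Therefore
$$\exp\Big(\pm\frac{Y_t}{4\sigma}-\frac1{8\sigma^2}\sum_{s\leq t}(a_s')^2\Big)$$
are supermartingales. By the maximal inequality, $\max_t|Y_t|\leq8\Lambda\sigma$ for all the $K^2$ entries, except with probability $2K^2e^{-2\Lambda+1/8}\leq e^{-\Lambda}$.

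Over all $\omega$ and $\sigma$ the exceptional probability is at most $(\Lambda+1)e^{L^2-\Lambda}\leq4^{-L}$. Outside this event take $\sigma\in[\nu,2\nu)$, as \eqref{nu} allows. Then $a_t'=a_t$ for all $t$, and $\|M_t-\ell_tI\|\leq16K\Lambda\nu+1\leq L^6\nu$.
\end{proof}

\section{Determinantal inequalities}

In this section we use the bound on the index to control the total variation of the sequence $\ell_t$. We begin with a single step of the walk.

\begin{lemma}\label{det}
Let $A$ be a symmetric $N\times N$ matrix with at most $K-13$ negative eigenvalues, and let $D=(A^2)^{1/2}$. For $E>0$ and $V\in\R^{N\times K}$ set
$$F(V)=EI+V^\top DV.$$
Suppose that $\|V^\top AV\|\leq E$ and $V^\top Aw=0$. If $g$ is a standard Gaussian vector of $\R^K$, then
$$\EE\,\frac{\det F(V)}{\det F(V+wg^\top)}\leq\Big(1+\frac{2|w^\top Aw|}{E}\Big)^{-1}.$$
\end{lemma}

\begin{proof}
Write $F=F(V)$ and $M=V^\top AV$, and put
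$$\widetilde V=\begin{pmatrix}D^{1/2}V\\ \sqrt E\,I\end{pmatrix},\qquad \widetilde w=\begin{pmatrix}D^{1/2}w\\0\end{pmatrix}.$$
Decompose $\widetilde w=\widetilde Vc+z$, with $c\in\R^K$ and $\widetilde V^\top z=0$. The matrix $F(V+wg^\top)$ is the Gram matrix of $\widetilde V+\widetilde wg^\top$, so it equals $(I+gc^\top)F(I+cg^\top)+|z|^2gg^\top$. Almost surely $(I+gc^\top)^{-1}g=g/(1+c^\top g)$, and taking determinants we get
\begin{equation}\label{rho}
\rho:=\frac{\det F(V+wg^\top)}{\det F}=(1+c^\top g)^2+|z|^2\,g^\top F^{-1}g.
\end{equation}

The definition of $z$ and the equation $V^\top Aw=0$ give, respectively,
\begin{align*}
|z|^2&=(w-Vc)^\top D(w-Vc)+E|c|^2,\\
w^\top Aw&=(w-Vc)^\top A(w-Vc)-c^\top Mc.
\end{align*}
Set $\beta=|z|^2/(2E)$. Since $-D\preceq A\preceq D$ and $\|M\|\leq E$, we obtain
\begin{equation}\label{beta}
|c|^2\leq2\beta,\qquad |w^\top Aw|\leq2E\beta.
\end{equation}
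If $\beta=0$ then $\rho=1$ and we are done, so assume $\beta>0$.

We now use the index. The vectors $u$ for which $Vu$ is orthogonal to the negative eigenvectors of $A$ form a space of dimension at least $13$. On this space
$$u^\top Fu=E|u|^2+u^\top Mu\leq2E|u|^2.$$
By the min-max principle $F$ has at least $13$ eigenvalues not exceeding $2E$. In the span of their eigenvectors choose a $12$-dimensional subspace orthogonal to $c$, and let $P$ be the orthogonal projection on it. Then $F^{-1}\succeq P/(2E)$, and \eqref{rho} gives
$$\rho\geq(1+c^\top g)^2+\beta|Pg|^2.$$
The two summands are independent. By \eqref{beta}, for $s\geq0$ their Laplace transforms satisfy
\begin{align*}
\EE\,e^{-s(1+c^\top g)^2}&=(1+2s|c|^2)^{-1/2}e^{-s/(1+2s|c|^2)}\leq e^{-s/(1+4s\beta)},\\
\EE\,e^{-s\beta|Pg|^2}&=(1+2s\beta)^{-6}\leq(1+4s\beta)^{-3}.
\end{align*}
Write $\rho^{-1}=\int_0^\infty e^{-s\rho}ds$ and substitute $y=s/(1+4s\beta)$:
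$$\EE\,\rho^{-1}\leq\int_0^\infty\frac{e^{-s/(1+4s\beta)}}{(1+4s\beta)^3}\,ds=\int_0^{1/(4\beta)}e^{-y}(1-4\beta y)\,dy\leq\frac1{1+4\beta}.$$
The last step uses $1-4\beta y\leq e^{-4\beta y}$. The second inequality in \eqref{beta} completes the proof.
\end{proof}

\begin{coro}[Bound on the variation]\label{variation}
On $\G$, outside an event of probability at most $4^{-L}$, the following holds for every $\omega\in\T$ and every power of two $E\in[1,2^\Lambda]$. If $\|M_t\|\leq E$ and $|a_t|\leq E$ for all $t$, then
$$\sum_{t=1}^T|a_t|\leq L^5E.$$
\end{coro}

\begin{proof}
Fix $\omega$ and $E$, and take $A=\omega Q$ in Lemma \ref{det}. The singular values of $\widetilde V$ are at least $1$, and the rounding \eqref{round} moves them by at most $2^{L-\Lambda}$. So the rounding changes $\det F$ by a factor of at most $(1+2^{L-\Lambda})^{2K}\leq e^{1/T}$ in either direction. Set
$$S_t=e^{-t/T}\,\frac{\det F(V_0)}{\det F(V_t)}\prod_{s\leq t}\Big(1+\frac{2|a_s|}{E}\Big).$$
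Let $\tau$ be the first $t$ with $\|M_t\|>E$, or $T$ if there is none. By (a) and Lemma \ref{det}, the sequence $S_{\min(t,\tau)}$ is a positive supermartingale starting from $1$. Hence $S_\tau\leq e^\Lambda$, except with probability $e^{-\Lambda}$. Over all $\omega$ and $E$ the exceptional probability is again at most $4^{-L}$.

Under the assumptions of the statement $\tau=T$. On $\G$, Lemma \ref{size} gives
$$\det F(V_T)/\det F(V_0)\leq(1+4^Le^{2\Lambda/3})^K\leq e^{K\Lambda}.$$
Therefore $\sum_t\ln(1+2|a_t|/E)\leq(K+1)\Lambda+1\leq L^5$. We conclude because $\ln(1+2y)\geq y$ for $0\leq y\leq1$.
\end{proof}

The algorithm never evaluates these determinants. This is why one walk can serve all the exponentially many $\omega$ at once.

We also need the rounding device of Gr\"otschel, Lov\'asz and Schrijver \cite[\S6.2]{GLS}, which likewise requires no access to the inequalities.

\begin{lemma}\label{lll}
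Given $x\in\Q^d$, one can compute $y\in\Q^d$, in time polynomial in $L$ and the length of $x$, such that every $\omega\in\T$ with $\omega(x)\geq-2^{-L^2}$ satisfies $\omega(y)\geq0$.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.39]{LLL}, for rational $0<\epsilon<1$ one finds in polynomial time integers $b,z_1,\dots,z_d$ with $1\leq b\leq2^{d(d+1)/4}\epsilon^{-d}$ and $|z_j-bx_j|\leq\epsilon$. Take $\epsilon=4^{-L}$, so that $b\leq2^{L^2/2}$, and put $y=z/b$. Then $b\,\omega(y)$ is an integer, and
$$b\,\omega(y)\geq b\,\omega(x)-\sqrt d\,|\omega|\,\epsilon\geq-2^{-L^2/2}-\sqrt d\,2^{-L}>-1.$$
Hence it is nonnegative.
\end{proof}

\section{The computation of a centerpoint in polynomial time}

We first prove the result for arbitrary quadratic forms, and then specialize it to points. No general position is assumed in either statement.

\begin{teo}\label{forms}
Let $Q_0=I,Q_1,\dots,Q_d$ be symmetric integer matrices of size $N>(d+1)(r+13)$, and let $L$ satisfy \eqref{L}. There is a randomized algorithm, using $L^{O(1)}$ bit operations, which with probability at least $1-2^{-L}$ returns $y\in\Q^d$ such that
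$$\omega(y)\geq0\quad\text{for every integer }\omega\in\Omega_r\text{ with }|\omega|\leq2^L.$$
\end{teo}

\begin{proof}
Run the walk, put $x=(\xi_1,\dots,\xi_d)/\xi_0$, and return the point $y$ of Lemma \ref{lll}. The running time is polynomial by Lemma \ref{size}. With probability at least $1-3\cdot4^{-L}\geq1-2^{-L}$, the event $\G$ and the conclusions of Lemma \ref{noise} and Corollary \ref{variation} all hold. Assume this, and fix $\omega\in\T$. We shall prove that
\begin{equation}\label{goal}
\langle\omega,\xi\rangle=\frac1T\sum_{t=1}^T\ell_t\geq-4^L.
\end{equation}
This gives $\omega(x)\geq-4^Le^{-8L^2}\geq-2^{-L^2}$, and hence $\omega(y)\geq0$.

Set $\Delta=L^6\nu$. The matrix $M_t$ has at most $r<K$ negative eigenvalues, so it has a nonnegative one. By Lemma \ref{noise},
\begin{equation}\label{lower}
\ell_t\geq-\Delta\quad\text{for all }t.
\end{equation}
If $\nu^2\leq2|\omega|^2$, then $\Delta\leq4^L$ and \eqref{goal} follows. We may therefore assume that $\nu^2<2\sum_ta_t^2$.

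Let $\ell=\max_{0\leq t\leq T}\ell_t\geq0$. By \eqref{lower} and Lemma \ref{noise} we have $\|M_t\|\leq\ell+2\Delta$. Choose a power of two $E$ with $\ell+2\Delta\leq E<2(\ell+2\Delta)$. By \eqref{nu} we have $|a_t|\leq E$ and $\ell\leq T\eta\nu$, and consequently $1\leq E\leq2^\Lambda$. Corollary \ref{variation} now gives
$$\nu^2<2\eta\nu\sum_t|a_t|\leq4\eta\nu L^5(\ell+2L^6\nu).$$
Since $8\eta L^{11}\leq1/2$, we obtain
\begin{equation}\label{excursion}
\ell\geq\frac{\nu}{8\eta L^5}.
\end{equation}

The sequence $\ell_t$ climbs from $0$ to $\ell$ by increments of absolute value at most $\eta\nu$. So at least $\ell/(2\eta\nu)$ of its terms are at least $\ell/2$. Using \eqref{lower} for the other terms, and then \eqref{excursion}, we get
$$\sum_{t=1}^T\ell_t\geq\frac{\ell^2}{4\eta\nu}-T\Delta\geq\frac{\nu}{\eta^2}\Big(\frac{L^{12}}{256}-L^{10}\Big)>0.$$
This proves \eqref{goal}.
\end{proof}

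\begin{teo}\label{main}
Given $p_1,\dots,p_n\in\Q^d$ and an integer $s\geq1$, a randomized algorithm computes, with probability at least $1-2^{-s}$, a point $y\in\Q^d$ with
$$\depth(y)\geq\Big\lceil\frac{n}{d+1}\Big\rceil.$$
Its running time is polynomial in $n$, $d$, $s$ and the bit length of the points.
\end{teo}

\begin{proof}
After a dilation we may assume that the coordinates are integers of absolute value at most $B\geq1$, with $\log B$ polynomial in the length of the input. Put
$$k=\lceil n/(d+1)\rceil,\qquad m=13(d+1)+1,\qquad r=m(k-1),$$
and take the forms of Lemma \ref{depth}. Since $n\geq(d+1)(k-1)+1$, we have
$$N=nm\geq(d+1)r+m>(d+1)(r+13).$$
Let $L$ be the least integer with $L\geq\max\{100,N,s\}$ and $2^L\geq(d+1)!\,B^d$. It satisfies \eqref{L}, because $\|\omega Q\|=\max_i|\omega(p_i)|\leq\sqrt{d+1}\,B|\omega|$. The point given by Theorem \ref{forms} passes all the tests of Lemma \ref{depth}, so its depth is at least $k$.
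\end{proof}

\begin{remark}
The algorithm is of Monte Carlo type, and its number of steps depends on the bit length. We do not obtain a deterministic or a strongly polynomial algorithm, nor a Tverberg partition of the points.
\end{remark}

\begin{remark}
A point of depth greater than $f$ lies in the convex hull of any $n-f$ of the $p_i$. Finding such a point is the geometric step in the protocols of \cite{MHVG} for agreement on a vector among processes of which $f$ are faulty. Theorem \ref{main} performs this step in polynomial time for all $n\geq(d+1)f+1$, which is the whole range where such a point always exists.
\end{remark}

\end{document}
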